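\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}

\title{Factor-of-iid Schreier decorations of regular trees\\ and of their products with Euclidean grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
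Bencs, Hru\v{s}kov\'a and T\'oth constructed factor-of-iid Schreier decorations of the Euclidean grids and left the case of regular trees open. We show that $T_{2d}\times\mathbb{Z}^m$ has such a decoration for all $d\geq1$ and $m\geq0$, with the bi-infinite path as the only exception. In particular, this holds for every tree $T_{2d}$ with $d\geq2$.

The same argument gives a factor-of-iid proper edge $D$-colouring of $T_D$ for every $D\geq3$, which answers a question of Lyons. It applies to all regular acyclic graphings with a spectral gap. We also exhibit a one-ended hyperfinite cubic bipartite graphing with no measurable edge $3$-colouring, answering a question of Bowen, Kun and Sabok.
\end{abstract}

\section{Introduction}

To give a $2d$-regular graph $G$ a \emph{Schreier decoration} is to orient its edges and colour them with $d$ colours so that each colour enters and leaves each vertex exactly once. This presents $G$ as a Schreier graph of the free group $F_d$. The decoration is a \emph{factor of iid} if it is a measurable, $\Aut(G)$-equivariant function of independent uniform labels on the vertices.

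T\'oth \cite{toth} showed that invariant random Schreier decorations exist on all unimodular $2d$-regular graphs. Bencs, Hru\v{s}kov\'a and T\'oth \cite{bht} asked which transitive graphs have one that is a factor of iid. They constructed finitary factors on the grids $\Lambda_\square^m$, $m\geq2$, and on the Archimedean lattices of even degree, and observed that the bi-infinite path $P$ has no such factor at all. Their constructions rest on a hierarchy of finite clusters, which non-amenable graphs do not have. The case of the regular tree $T_{2d}$ is stated as open in their companion paper \cite{bht2}.

We extend the existence part of their theorem on grids to the following family. Here $\times$ is the Cartesian product, $T_2=\Lambda_\square^1=P$, and $\Lambda_\square^0$ is a single vertex.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $m\geq0$. The graph $T_{2d}\times\Lambda_\square^m$ has a factor-of-iid Schreier decoration if and only if $(d,m)\neq(1,0)$. In particular, $T_{2d}$ has one for every $d\geq2$.
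\end{theorem}

The case $d=1$ is the result of \cite{bht}, which we quote. As far as we know, all cases with $d\geq2$ are new. The companion statement for edge colourings answers a question of Lyons \cite[Question 2.4]{lyons}.

\begin{theorem}\label{thm:colouring}
For every $D\geq3$, the tree $T_D$ has a factor-of-iid proper edge colouring with $D$ colours.
\end{theorem}

For trees, both theorems are instances of one result about \emph{treeings}, that is, acyclic graphings.

\begin{theorem}\label{thm:treeing}
Let $\G$ be a $D$-regular treeing with a spectral gap, $D\geq3$. Then $\G$ has a measurable proper edge $D$-colouring. If $D$ is even, it also has a measurable Schreier decoration.
\end{theorem}

The spectral gap cannot be dropped. Kun \cite{kun} constructed regular treeings without measurable perfect matchings, and Kun and T\'oth \cite{kuntoth} constructed treeings with a measurable balanced orientation but no measurable Schreier decoration.

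Let us recall what was known. On grids, optimal edge colourings exist even in the Borel setting \cite{gr,weilacher}. Balanced orientations, which are Schreier decorations with the colours forgotten, exist on one-ended hyperfinite graphings with even degrees \cite{bks}. They also exist as factors of iid on non-amenable unimodular quasi-transitive graphs with even degrees \cite{bht2}; see also \cite{thornton-or}. On trees, the perfect matching theorem of Lyons and Nazarov \cite{ln} allows one to peel off all colours but the last two \cite{lyons,bht2}. Measurable edge colourings with $D+1$ colours exist by \cite{clp,gp}. Decorations that fail on a set of arbitrarily small measure exist by \cite{toth,grebik,thornton}. The remaining difficulty was to remove the last errors without a spare colour.

As in \cite{el,ln}, we build a sequence of approximate solutions in which the changes are summable. An erroneous edge can be corrected by switching two colours along the Kempe chain that starts at it. When errors have density $\eps$, however, such chains may have length of order $1/\eps$, and then each halving of $\eps$ changes a constant fraction of the graph. The new idea is to first switch \emph{every} Kempe chain with a small probability. This creates very few errors, and it turns the chain starting at an error into a random walk. The spectral gap forces this walk to end within $L$ steps with probability at least of order $\eps L$, for a suitable $L$ much smaller than $1/\eps$. We then correct only those errors whose chains have become short.

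Our results have two limitations. Unlike the factors in \cite{bht}, ours are not shown to be finitary. We also do not characterise all transitive graphs with a factor-of-iid Schreier decoration. For edge colourings, the following example shows that two-endedness is not the only obstruction in the amenable setting. It gives a negative answer to a question of Bowen, Kun and Sabok \cite[Section 1.1]{bks}.

\begin{proposition}\label{prop:example}
There is a one-ended hyperfinite $3$-regular bipartite graphing with no measurable proper edge $3$-colouring.
\end{proposition}

Section~\ref{sec:basics} fixes notation. Section~\ref{sec:chains} analyses the random switches, and Section~\ref{sec:proofs} proves the three theorems. Section~\ref{sec:ramifications} contains a consequence for general factors on trees and the proof of Proposition~\ref{prop:example}. We close with open questions in Section~\ref{sec:questions}.

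\section{Notation and basics}\label{sec:basics}

\subsection{Graphings and factors of iid}

A \emph{graphing} $\G$ is a bounded-degree Borel graph on a standard probability space $(V,\mu)$ that satisfies the \emph{mass transport principle}
\[
\int\sum_w\varphi(v,w)\,d\mu(v)=\int\sum_w\varphi(w,v)\,d\mu(v)
\]
for every Borel function $\varphi\geq0$ on pairs of vertices in the same component. We discard invariant null sets without comment. If $\G$ is $D$-regular, we give a Borel set $Z$ of edges the measure $\nu(Z)=\frac1D\int\deg_Z\,d\mu$. We often use that a Borel graph of maximum degree $\Delta$ has a Borel proper $(\Delta+1)$-colouring, and hence a Borel maximal independent set \cite{kst}.

For $g\in L^2(\mu)$, put
\[
\mathcal{E}_\pm(g)=\int\sum_{w\sim v}\big(g(v)\pm g(w)\big)^2\,d\mu(v).
\]
We say that $\G$ has a \emph{spectral gap} if $\mathcal{E}_-(g)\geq\lambda\operatorname{Var}(g)$ for some $\lambda>0$ and all $g$. The letters $c$ and $C$ denote positive constants that depend only on $\G$ and may change from line to line.

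Let $G$ be a connected unimodular transitive graph. The vertices of its \emph{Bernoulli graphing} are the isomorphism classes of rooted copies of $G$ with iid uniform labels, and its edges move the root to a neighbour. Almost every component is isomorphic to $G$, and measurable decorations of this graphing are the same as factor-of-iid decorations of $G$. If $G$ is non-amenable, its Bernoulli graphing has a spectral gap \cite[Theorem 2]{bht2}; for Cayley graphs this goes back to \cite{ln}.

\subsection{Labellings}

Let $\G$ be $D$-regular. Fix a set $S$ of $D$ symbols and an involution $s\mapsto\bar s$ of $S$ which is \emph{either the identity or has no fixed point}.

\begin{defi}[Labelling]
A \emph{labelling} $\alpha$ is a Borel choice, for each vertex $v$, of a bijection $\alpha(v,\cdot)$ from the neighbours of $v$ to $S$. We call $\alpha(v,w)$ the label of the edge $vw$ at $v$. The edge is \emph{good} if $\alpha(w,v)=\overline{\alpha(v,w)}$, and \emph{bad} otherwise. The \emph{defect} $\eps(\alpha)$ is the $\nu$-measure of the set of bad edges. We put
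\[\dist(\alpha,\alpha')=\mu\{v:\alpha(v,\cdot)\neq\alpha'(v,\cdot)\}.\]
\end{defi}

Labellings exist, since $V$ has a Borel linear order. A labelling of defect $0$ is a proper edge $D$-colouring when the involution is the identity, and a Schreier decoration when it has no fixed point.

\subsection{The double cover}

Let $\hat V=V\times\{+,-\}$, with the product $\hat\mu$ of $\mu$ and the uniform measure. We call its elements \emph{nodes}. The \emph{double cover} of $\G$ is the graphing on $\hat V$ in which $(v,+)$ is joined to $(w,-)$ whenever $v\sim w$. For $f\in L^2(\hat\mu)$, put
\[
\mathcal{E}(f)=\int\sum_{w\sim v}\big(f(v,+)-f(w,-)\big)^2\,d\mu(v).
\]

\begin{lemma}\label{lem:cover}
If $\G$ has a spectral gap, then $\hat V$ has a measurable partition into at most two parts, each a union of components of the double cover, such that
\[\|f-\Pi f\|^2\leq C\,\mathcal{E}(f)\qquad\text{for all }f\in L^2(\hat\mu).\]
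Here $\Pi$ is the conditional expectation with respect to the partition.
\end{lemma}

\begin{proof}
Write $f(v,\pm)=g(v)\pm h(v)$. By mass transport, $\mathcal{E}(f)=\mathcal{E}_-(g)+\mathcal{E}_+(h)$. So if $\mathcal{E}_+(h)\geq c\|h\|^2$ for all $h$, the trivial partition works.

Otherwise, take unit vectors $h_n$ with $\mathcal{E}_+(h_n)\to0$. As $\mathcal{E}_-(|h_n|)\leq\mathcal{E}_+(h_n)$, the gap gives $|h_n|\to1$ in $L^2$. The signs $\sigma_n\colon V\to\{\pm1\}$ of $h_n$ therefore satisfy $\mathcal{E}_+(\sigma_n)\to0$. Since $\mathcal{E}_-(\sigma_n\sigma_l)\leq2\mathcal{E}_+(\sigma_n)+2\mathcal{E}_+(\sigma_l)$, the gap also shows that $\sigma_n$ is close to $\sigma_l$ or to $-\sigma_l$ when $n$ and $l$ are large. After changing signs, a subsequence converges to some $\sigma\colon V\to\{\pm1\}$ with $\mathcal{E}_+(\sigma)=0$. The sets $\{(v,\sigma(v))\}$ and $\{(v,-\sigma(v))\}$ then split the double cover into two copies of $\G$, and we apply the gap to each.
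\end{proof}

\section{Kempe chains and their random switches}\label{sec:chains}

In this section, $\G$ is a $D$-regular treeing with a spectral gap, $\alpha$ is a labelling of defect $\eps>0$, and $N=\binom D2$.

\subsection{Chains}

\begin{defi}[Chain]
Let $Z$ be a Borel set of edges containing all bad edges. A \emph{port} is a pair $(v,\{s,t\})$, where $v\in V$ and $s\neq t$ are symbols. The ports $(v,\{s,t\})$ and $(w,\{\bar s,\bar t\})$ are \emph{linked} if $vw$ is an edge outside $Z$ and $\alpha(v,w)\in\{s,t\}$. The components of the resulting graph on ports are the \emph{$(\alpha,Z)$-chains}. To \emph{switch} a chain is to exchange the labels $s$ and $t$ at $v$ for each of its ports $(v,\{s,t\})$.
\end{defi}

A port has at most two links, and they run along different edges. As $\G$ is acyclic, a chain therefore traces a path, and every vertex lies on exactly $N$ distinct chains.

Switching a chain keeps all edges outside $Z$ good. Indeed, if the label of such an edge changes from $s$ to $t$ at one end, then it changes from $\bar s$ to $\bar t$ at the other. The same holds when we simultaneously switch a family of chains whose ports at any one vertex are disjoint pairs.

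\begin{lemma}\label{lem:cut}
For every $\eta>0$, we can choose $Z$ so that $\nu(Z)\leq\eps+\eta$ and the $(\alpha,Z)$-chains have bounded length.
\end{lemma}

\begin{proof}
Start with $Z$ equal to the set of bad edges. In the chains with at least $R$ links, choose a Borel maximal set of links whose distances along each chain exceed $2R$. Every chosen link has at least $R$ links within distance $R$ on its chain, and these sets are disjoint. By mass transport, the edges carrying a chosen link have measure at most $C/R$. By maximality, adding them to $Z$ leaves only chains of length $O(R)$. Now take $R$ large.
\end{proof}

For the rest of the section, fix such a set $Z$ with $\nu(Z)\leq2\eps$.

\subsection{The perturbed labelling}\label{subsec:noise}

We concentrate on one type of bad edge. For a symbol $x$, let $v'$ denote the neighbour of $v$ with $\alpha(v,v')=x$. For $y\neq x$, put $A_{x,y}=\{v:\alpha(v',v)=\bar y\}$. The measures of these $D(D-1)$ sets add up to $D\eps$. So we can fix $x\neq y$ and a Borel set $A\subseteq A_{x,y}$ such that
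\begin{equation}\label{eq:A}
\frac{\eps}{2D}\leq\mu(A)\leq D\eps
\end{equation}
and $\hat A=A\times\{+\}$ lies in a single part $U$ of the partition from Lemma~\ref{lem:cover}. For $v\in A$, the edge $vv'$ is bad, and it would become good if its label at $v$ were changed from $x$ to $y$.

Set
\[\delta=\frac{\eps^{3/5}}{40D^2N},\]
so that $(1-\delta)^{4N}\geq\frac12$. Declare each $(\alpha,Z)$-chain \emph{active} with probability $\delta$, independently. For now, we toss these coins in one tree at a time. The probabilities that we compute are Borel functions of the location, and a Borel outcome will be selected in Section~\ref{sec:proofs}.

A vertex, or a node above it, is \emph{quiet} if it lies on no active chain. This has probability $\rho=(1-\delta)^N\geq\frac12$. We define a labelling $\beta$ as follows. At a vertex that lies on exactly one active chain, exchange the two labels of the port of that chain. At all other vertices, keep $\alpha$. Then
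\begin{equation}\label{eq:good}
\text{an edge outside $Z$ is $\beta$-good if at most one active chain meets its set of endpoints.}
\end{equation}
Let $W$ be the set of edges $e$ such that at least two active chains come within distance $1$ of $e$. All $\beta$-bad edges lie in $Z\cup W$. At most $2DN$ chains come that close to a given edge, so
\begin{equation}\label{eq:W}
\Prob[e\in W]\leq2D^2N^2\delta^2=\frac{\eps^{6/5}}{800D^2}.
\end{equation}

A node $(v,+)$ has \emph{entry label} $x$ and \emph{exit label} $y$. A node $(v,-)$ has entry label $\bar y$ and exit label $\bar x$. The \emph{route} from a node $p$ is the walk $p=p_0,p_1,\dots$ in the double cover that leaves each node along the edge whose $\beta$-label there is the exit label. If that edge is $\beta$-good, then its label at the next node is the entry label. So a route does not backtrack as long as it uses $\beta$-good edges.

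\begin{defi}[Hop]
A quiet node $p$ \emph{hops} to $q$ if $q=p_j$ is the first quiet node after $p$ on the route from $p$, and the following hold: $j\leq3$, none of the $j$ edges traversed is in $Z$, and at most one active chain meets $\{p_0,\dots,p_j\}$. We write $H(p)\in\{0,1,\dots,\infty\}$ for the number of consecutive hops that can be made from $p$.
\end{defi}

By \eqref{eq:good}, hops use only $\beta$-good edges. Put
\[
Q(p,q)=\Prob[p\text{ hops to }q\mid p\text{ is quiet}],\qquad k(p)=1-\sum_qQ(p,q).
\]
Let $Q$ act on functions by $Qf(p)=\sum_qQ(p,q)f(q)$. By mass transport, its adjoint on $L^2(\hat\mu)$ is $Q^*f(q)=\sum_pQ(p,q)f(p)$.

\begin{lemma}\label{lem:hops}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $Q\one\leq\one$ and $Q^*\one\leq\one-\one_{\hat A}$.
\item If a quiet node does not hop, then one of the first three edges of its route lies in $Z\cup W$. Consequently, $\int k\,d\hat\mu\leq C\eps$.
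\item Given that $p$ is quiet, the successive hops from $p$ form a Markov chain with kernel $Q$ and killing probability $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A node hops to at most one node. A hop ending at $q$ can be retraced from $q$ by following entry labels until a quiet node is reached. So at most one node hops to $q$, and only if $q$ is quiet. All nodes are quiet with the same probability $\rho$, whence $Q^*\one\leq\one$. At a quiet node of $\hat A$, the edge with the entry label lies in $Z$, so no hop ends there.

(ii) Suppose that $p_0$ is quiet, does not hop, and none of the three edges lies in $Z\cup W$. Since $p_1p_2\notin W$, at most one active chain meets $\{p_0,\dots,p_3\}$. So none of $p_1,p_2,p_3$ is quiet, and they all lie on the same active chain $K$.

By acyclicity, $K$ uses the edges $p_1p_2$ and $p_2p_3$. Passing from $\alpha$ to $\beta$ only exchanges the two labels of a port, so the port of $K$ at $p_2$ consists of the entry and exit labels of $p_2$. The linked port at $p_1$ then consists of the entry and exit labels of $p_1$. In particular, it contains the label of $p_1p_0$ at $p_1$. This edge is not in $Z$, so $K$ passes through $p_0$, a contradiction.

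By \eqref{eq:W} and mass transport, it follows that $\int k\,d\hat\mu\leq C(\nu(Z)+\delta^2)\leq C\eps$.

(iii) Whether $p$ hops to $q$ depends only on the coins of the chains that meet the path between them. Condition on $q$ being quiet, and let $v$ be its vertex. This fixes the coins of the chains through $v$. Every other chain of the tree lies in a single branch at $v$. A sequence of hops ending at $q$ traces a non-backtracking path, so it lies in the branch behind the edge with the entry label. A hop starting at $q$ lies in the branch behind the edge with the exit label. These branches are different, so the two events are conditionally independent. The claim follows by induction on the number of hops.
\end{proof}

\subsection{Many routes end early}

The switches allow a route to cross an edge of any label. This lets us transfer the spectral gap from $\G$ to $Q$.

\begin{lemma}\label{lem:energy}
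Every measurable $f\colon\hat V\to[0,1]$ satisfies
\[\|f-\Pi f\|^2\leq C\big(\delta^{-1}\langle f,f-Qf\rangle+\eps\big).\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hops}(i),
\[
\mathcal{D}(f):=\int\sum_qQ(p,q)\big(f(p)-f(q)\big)^2\,d\hat\mu(p)
=\langle f^2,Q\one+Q^*\one\rangle-2\langle f,Qf\rangle\leq2\langle f,f-Qf\rangle.
\]
By Lemma~\ref{lem:cover}, it suffices to show that $\mathcal{E}(f)\leq C(\delta^{-1}\mathcal{D}(f)+\eps)$.

Adjacent pairs $(v,w)$ for which some edge at $v$ or $w$ lies in $Z$ contribute at most $C\eps$ to $\mathcal{E}(f)$. Consider any other adjacent pair, and let $z=\alpha(v,w)$.

If $z=y$, then $(v,+)$ hops to $(w,-)$ whenever both are quiet, so $Q((v,+),(w,-))\geq\frac12$. If $z=x$, then likewise $Q((w,-),(v,+))\geq\frac12$.

Now let $z\notin\{x,y\}$, and define $u_1,u_2$ by $\alpha(v,u_1)=x$ and $\alpha(w,u_2)=\bar x$. As above,
\[
Q\big((u_1,-),(v,+)\big)\geq\tfrac12\qquad\text{and}\qquad Q\big((w,-),(u_2,+)\big)\geq\tfrac12.
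\]
The chain $K$ through the ports $(v,\{y,z\})$ and $(w,\{\bar y,\bar z\})$ contains neither $u_1$ nor $u_2$. With probability at least $\delta(1-\delta)^{4N}\geq\delta/2$, it is the only active chain meeting $\{u_1,v,w,u_2\}$. On this event, $\beta(v,w)=y$, and $(u_1,-)$ hops to $(u_2,+)$ by way of $(v,+)$ and $(w,-)$. Hence
\[Q\big((u_1,-),(u_2,+)\big)\geq\delta/2.\]

In every case, $(v,+)$ is joined to $(w,-)$ by at most three transitions, taken in either direction, each of $Q$-weight at least $\delta/2$. Each transition is used for boundedly many pairs $(v,w)$. The Cauchy--Schwarz inequality and mass transport give the required bound.
\end{proof}

Let $H_A$ have the law of $H(p)$, where $p$ is a $\hat\mu$-random element of $\hat A$ and the coins are conditioned on $p$ being quiet.

\begin{proposition}\label{prop:short}
There is a constant $M$, depending only on $\G$, such that $L=\lceil M\eps^{-4/5}\rceil$ satisfies
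\[\theta:=\Prob[H_A<2L]\geq\tfrac12\eps^{1/5}.\]
\end{proposition}

\begin{proof}
Let $a=\hat\mu(\hat A)=\mu(A)/2$. By Lemma~\ref{lem:hops}(iii),
\begin{equation}\label{eq:law}
a\,\Prob[H_A=t]=\langle\one_{\hat A},Q^tk\rangle,\qquad a\,\Prob[H_A\geq t]=\langle\one_{\hat A},Q^t\one\rangle.
\end{equation}
We compare the nodes that lie shortly before the end of a route with those that lie shortly after a start in $\hat A$. Put
\[
f=\sum_{t<L}Q^tk,\qquad g_n=\sum_{t<n}(Q^*)^t\one_{\hat A},\qquad g=g_L.
\]
The value $f(p)$ is the probability that $H(p)<L$ given that $p$ is quiet, so $0\leq f\leq1$. Since $g_{n+1}=\one_{\hat A}+Q^*g_n$, Lemma~\ref{lem:hops}(i) and induction give $0\leq g_n\leq1$. Hence $g_\infty\leq1$. By \eqref{eq:law}, $a\,\E[H_A+1]=\int g_\infty\,d\hat\mu\leq1$, so $H_A$ is almost surely finite. Hops follow edges of the double cover, so $g_\infty$ vanishes outside $U$.

The sums telescope to give $f-Qf\leq k$ and $g-Q^*g\leq\one_{\hat A}$. Therefore
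\[
\langle f,f-Qf\rangle\leq\int k\,d\hat\mu\leq C\eps,\qquad\langle g,g-Qg\rangle=\langle g-Q^*g,g\rangle\leq a\leq D\eps.
\]
By Lemma~\ref{lem:energy}, there is a constant $C_0$, independent of $M$, such that
\begin{equation}\label{eq:variance}
\|f-\Pi f\|\,\|g-\Pi g\|\leq C_0\,\eps^{2/5}.
\end{equation}
On the other hand, \eqref{eq:law} yields
\begin{align*}
\int_Ug\,d\hat\mu&=a\sum_{t<L}\Prob[H_A\geq t]\geq aL(1-\theta),\\
\int_Uf\,d\hat\mu&\geq\langle g_\infty,f\rangle=a\sum_{s\geq0}\sum_{t<L}\Prob[H_A=s+t]=a\,\E\min(H_A+1,L)\geq aL(1-\theta),\\
\langle g,f\rangle&=a\sum_{s,t<L}\Prob[H_A=s+t]\leq aL\theta.
\end{align*}
The first two lines give $\langle\Pi g,\Pi f\rangle\geq(aL)^2(1-\theta)^2$. Together with the third line and \eqref{eq:variance}, this shows that
\[
aL\theta\geq(aL)^2(1-\theta)^2-C_0\,\eps^{2/5}.
\]
By \eqref{eq:A}, $aL\geq M\eps^{1/5}/(4D)$. Choose $M\geq16D$ with $M^2\geq128D^2C_0$, so that $C_0\eps^{2/5}\leq(aL)^2/8$. If $\theta\leq\frac12$, we obtain $\theta\geq aL/8\geq\frac12\eps^{1/5}$. If $\theta>\frac12$, the claim holds because $\eps\leq1$.
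\end{proof}

\section{Schreier decorations as factors of iid}\label{sec:proofs}

\subsection{Treeings and regular trees}

Let $\G$ still be a $D$-regular treeing with a spectral gap.

\begin{proposition}\label{prop:round}
For every labelling $\alpha$ of defect $\eps>0$, there is a labelling $\alpha'$, of defect $\eps'$, such that
\[
\eps'\leq\eps-\frac{\eps^{6/5}}{640D^2}\qquad\text{and}\qquad\dist(\alpha,\alpha')\leq C\eps^{-4/5}(\eps-\eps').
\]
\end{proposition}

\begin{proof}
Put $\gamma=\eps^{6/5}/(640D^2)$. Take $Z$ from Lemma~\ref{lem:cut} with $\nu(Z)\leq\eps+\gamma$, and keep the notation of Section~\ref{sec:chains}.

\medskip\noindent\textbf{Step 1. Choosing the coins.}
Let $B$ be the set of those $v\in A$ for which $v$ and $v'$ are quiet and $H(v,+)<2L$. Neither chains nor hops cross the edge $vv'\in Z$. So whether $v'$ is quiet is independent of the other two conditions. By \eqref{eq:A} and Proposition~\ref{prop:short},
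\begin{equation}\label{eq:B}
\int_A\Prob[v\in B]\,d\mu(v)=\rho^2\theta\,\mu(A)\geq\frac{\eps^{6/5}}{16D}=40D\gamma.
\end{equation}
The event $v\in B$ depends only on the coins of the chains within distance $6L$ of $v$.

The chains have bounded length. So they have a Borel colouring with finitely many colours in which distinct chains within distance $12L$ of each other get different colours. Let us toss one coin for each colour and use it for all chains of that colour. This does not change the probability that a given vertex is quiet or lies in $B$, or that a given edge lies in $W$. There are now finitely many outcomes, and each makes $\beta$, $B$ and $W$ Borel.

Write $b=\mu(B)/(10D)$, and let $\kappa$ be the measure of the set of vertices that are not quiet. We have $\E b\geq4\gamma$ by \eqref{eq:B}, $\E\nu(W)\leq\gamma$ by \eqref{eq:W}, and $\E\kappa\leq N\delta$. Hence we can fix an outcome with
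\begin{equation}\label{eq:outcome}
b\geq2\gamma+\nu(W)+\frac{\gamma\kappa}{N\delta}.
\end{equation}

\noindent\textbf{Step 2. Choosing the chains to switch.}
From now on, chain means $(\beta,Z\cup W)$-chain. For $v\in B$, let $K_v$ be the chain through $(v,\{x,y\})$, and let $K'_v$ be the chain through $(v',\{\bar x,\bar y\})$.

Both $v$ and $v'$ are quiet, so $\beta(v,v')=x$ and $\beta(v',v)=\bar y$. As $vv'\in Z$, the two ports are ends of their chains. Moreover, $K_v\neq K'_v$, because they lie on different sides of $vv'$. The chain $K_v$ follows the route from $(v,+)$ up to its first edge in $Z\cup W$. There are fewer than $2L$ hops from $(v,+)$, so by Lemma~\ref{lem:hops}(ii), $K_v$ has at most $6L$ vertices.

Say that $u,v\in B$ \emph{conflict} if $K_u=K'_v$ or $K_v=K'_u$. A chain has at most two end ports, and each of the two ports above determines $v$. So every vertex of $B$ conflicts with at most four others. Choose a Borel set $B_0\subseteq B$ without conflicts such that $\mu(B_0)\geq\mu(B)/5$.

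\medskip\noindent\textbf{Step 3. Repairing.}
Obtain $\alpha'$ from $\beta$ by switching each chain in the set $\{K_v:v\in B_0\}$ once. Every port involved carries the pair $\{x,y\}$ or the pair $\{\bar x,\bar y\}$. By our assumption on the involution, these pairs are equal or disjoint. So the switches can be made simultaneously, and all edges outside $Z\cup W$ stay good.

For $v\in B_0$, the label of $vv'$ at $v$ becomes $y$. Its label at $v'$ remains $\bar y$, because $K'_v$ is not switched. Thus $vv'$ becomes good. These edges lie in $Z$ and have measure at least $\mu(B_0)/D\geq2b$. By \eqref{eq:outcome},
\[
\eps'\leq\eps+\gamma+\nu(W)-2b\leq\eps-b\leq\eps-\gamma.
\]
By mass transport and \eqref{eq:outcome} again,
\[
\dist(\alpha,\alpha')\leq\kappa+6L\mu(B)\leq\Big(\frac{N\delta}{\gamma}+60DL\Big)b\leq C\eps^{-4/5}(\eps-\eps').\qedhere
\]
\end{proof}

Iterating gives a quantitative form of Theorem~\ref{thm:treeing}.

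\begin{theorem}\label{thm:stability}
Every labelling $\alpha$ of $\G$ is within distance $C\eps(\alpha)^{1/5}$ of a labelling of defect $0$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:round} repeatedly, starting from $\alpha_0=\alpha$ and stopping if the defect reaches $0$. The defects $\eps_n$ of the labellings $\alpha_n$ decrease to $0$, and
\[
\sum_n\dist(\alpha_n,\alpha_{n+1})\leq C\sum_n\eps_n^{-4/5}(\eps_n-\eps_{n+1})\leq C\int_0^{\eps_0}t^{-4/5}\,dt=5C\eps_0^{1/5}.
\]
By the Borel--Cantelli lemma, $\alpha_n(v,\cdot)$ is eventually constant for almost every $v$. Almost every edge that is bad in the limit is bad for all large $n$. So the limit has defect $0$ by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:treeing} and~\ref{thm:colouring}, and of Theorem~\ref{thm:main} for $m=0$, $d\geq2$]
Applying Theorem~\ref{thm:stability} to an arbitrary labelling, with either kind of involution, proves Theorem~\ref{thm:treeing}. For $D\geq3$, the Bernoulli graphing of $T_D$ is a $D$-regular treeing with a spectral gap, so the statements about trees follow.
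\end{proof}

\subsection{Products with grids}

The cases of Theorem~\ref{thm:main} with $d=1$ are in \cite{bht}: the path $P$ has no factor-of-iid Schreier decoration, while $\Lambda_\square^m$ has one for every $m\geq2$. So let $d\geq2$, $m\geq1$ and $G=T_{2d}\times\Lambda_\square^m$.

Call two edges at a vertex equivalent if they do not span a $4$-cycle. The tree edges form a class of size $2d$, and all other classes have size $2$. Hence automorphisms of $G$ map copies of the tree to copies of the tree, and copies of the grid to copies of the grid. If $m\geq2$, we decorate each copy of the tree as above and each copy of the grid by \cite{bht}, using disjoint sets of colours. This is $\Aut(G)$-equivariant.

The case $m=1$ needs another argument, because the copies of $P$ cannot be oriented on their own. In the spirit of the $4$-cycle patterns of \cite{bht}, we reroute them through squares.

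\begin{proof}[Proof of Theorem~\ref{thm:main} for $m=1$, $d\geq2$]
We call the copies of $T_{2d}$ \emph{layers} and the copies of $P$ \emph{columns}. A \emph{strip} is a set $\{u,v\}\times P$, where $uv$ is an edge of the tree. We work in the Bernoulli graphing of $G$, which has a spectral gap, and we give each vertex two independent labels.

\medskip\noindent\textbf{Step 1. Junctions.}
Use the first labels to give the layers independent factor-of-iid Schreier decorations. By symmetry, each edge of a layer receives each of the $2d$ possible combinations of colour and direction with equal probability.

A square $\{u,v\}\times\{n,n+1\}$ is a \emph{junction} if the following two conditions hold. Its two layer edges have the same colour and opposite directions. The second labels of its four vertices exceed those of all other vertices adjacent to it.

The second condition makes junctions vertex-disjoint. All squares are junctions with the same positive probability, and these events are independent for squares of one strip whose heights differ by at least $4$. So a given strip has no junction within distance $r$ of a given height with probability at most $Ce^{-cr}\leq Cr^{-2}$.

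Removing the edges of the junctions cuts the columns into finite \emph{segments}. Let $\mathcal{N}$ be the $4$-regular multigraph whose vertices are the junctions and whose edges are the segments. For a set $X$ of junctions, let $|X|$ be the $\mu$-measure of their vertices. For a set of segments, we use the $\mu$-measure of their endpoints. Mass transport holds in $\mathcal{N}$ with these measures.

\medskip\noindent\textbf{Step 2. Expansion of $\mathcal{N}$.}
Let $\partial X$ be the set of segments joining $X$ to its complement. We claim that
\begin{equation}\label{eq:iso}
|\partial X|\geq c|X|^{3/2}\qquad\text{whenever $X$ has at most half of the total measure.}
\end{equation}
Assign to each vertex the nearest junction on its column, breaking ties by the labels. Let $\tilde X$ be the set of vertices assigned to $X$. Both $\tilde X$ and its complement have measure at least $|X|$. By the spectral gap, the edges leaving $\tilde X$ have measure at least $c|X|$.

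Let $e$ be such an edge, and suppose that a strip containing $e$ has a junction within distance $r$ of $e$. Then the junctions assigned to the ends of $e$ are joined by a path of $\mathcal{N}$ that runs in the columns of these ends and stays within distance $r+3$ of $e$. This path contains a segment of $\partial X$. Each segment arises in this way from at most $Cr$ edges $e$. By mass transport,
\[c|X|\leq Cr|\partial X|+Cr^{-2}.\]
Taking $r$ to be a large constant multiple of $|X|^{-1/2}$ proves \eqref{eq:iso}.

\medskip\noindent\textbf{Step 3. A balanced orientation of $\mathcal{N}$.}
We use the augmenting path method of \cite{el,ln}. Start with any Borel orientation of $\mathcal{N}$. The \emph{excess} of a junction is its outdegree minus its indegree, which is even. A path is \emph{augmenting} if it is directed from a junction of positive excess to one of negative excess. Reversing it brings both excesses closer to $0$ by $2$ and changes no other excess.

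In stage $j\geq1$, take a Borel colouring of the paths of length at most $2^j$ with finitely many colours, such that paths of the same colour are vertex-disjoint. Go through the colours cyclically and indefinitely, each time reversing all augmenting paths of the current colour. Let $\xi_j$ be the integral of the positive part of the excess after stage $j$. By mass transport, it equals the integral of the negative part. The total measure of reversals in stage $j$ is at most $C2^j\xi_{j-1}$. So the stage converges almost everywhere, and afterwards no augmenting path of length at most $2^j$ remains.

After stage $j$, let $R_s$ be the set of junctions reachable in at most $s$ directed steps from a junction of positive excess. Define $R'_s$ in the same way, going backwards from the junctions of negative excess. For $t=2^{j-1}$, the sets $R_t$ and $R'_t$ are disjoint. By symmetry, we may assume that $R_t$ has at most half of the total measure.

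For $s\leq t$, the set $R_s$ contains no junction of negative excess, so at least half of $\partial R_s$ points outwards. By \eqref{eq:iso}, $|R_{s+1}|\geq|R_s|+c|R_s|^{3/2}$. Unless $|R_0|=0$, the quantity $|R_s|^{-1/2}$ therefore drops by at least a constant at each step. In either case, $\xi_j\leq C|R_0|\leq C4^{-j}$. Thus $\sum_j2^j\xi_{j-1}<\infty$, and the orientations converge almost everywhere to a balanced one.

\medskip\noindent\textbf{Step 4. The last colour.}
Give all segments a new colour and orient them as in Step 3. In each junction, two vertices have an incoming segment and two have an outgoing one.

If each of the two column edges of the junction joins vertices of different kinds, give these edges the new colour. Otherwise, each of the two layer edges joins vertices of different kinds, and we give those the new colour instead. In this case, we also replace the old arcs
\[(u,n)\to(v,n)\quad\text{and}\quad(v,n+1)\to(u,n+1)\]
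by the arcs
\[(u,n)\to(u,n+1)\quad\text{and}\quad(v,n+1)\to(v,n)\]
of the same old colour. This preserves all indegrees and outdegrees in that colour.

In both cases, orient each newly coloured edge away from the vertex whose segment is incoming. The result is a Schreier decoration of $G$.
\end{proof}

\section{Ramifications for factors on trees and for edge colourings}\label{sec:ramifications}

\subsection{Factors on trees}

Lyons \cite{lyons} and Thornton \cite{thornton} pointed out that a factor-of-iid Cayley diagram removes the difference between two notions of factor of iid. We can now draw this conclusion for trees.

\begin{corollary}
Let $D\geq3$, and let $\Gamma$ be $(\mathbb{Z}/2\mathbb{Z})^{*D}$ or, for even $D$, the free group $F_{D/2}$. The Bernoulli graphing of $T_D$ is the Schreier graph of an essentially free measure-preserving action of $\Gamma$. Moreover, a process on $T_D=\mathrm{Cay}(\Gamma)$ is an $\Aut(T_D)$-factor of iid if and only if it is a $\Gamma$-factor of iid with an $\Aut(T_D)$-invariant law.
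\end{corollary}

\begin{proof}
A labelling of defect $0$ defines the action, which is free because the components are trees.

Given a $\Gamma$-factor with invariant law, use one set of iid labels to produce a labelling of $T_D$ of defect $0$. This identifies $T_D$ with the Cayley graph, up to a translation by $\Gamma$. Apply the $\Gamma$-factor in these coordinates to a second set of iid labels. The resulting map does not depend on the translation, and it is $\Aut(T_D)$-equivariant. By invariance, its conditional law given the first labels is the required one. The converse is immediate.
\end{proof}

Together with \cite{ln}, our theorems also show that all four structures listed in \cite[Question 6.1]{bht} exist as factors of iid on $T_{2d}$ for $d\geq2$.

\subsection{A one-ended graphing with no optimal edge colouring}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
The \emph{canopy tree} is the tree whose leaves have level $0$, in which every vertex has one parent on the next level, and every vertex of positive level has two children. Take three copies of it, called \emph{sheets}, and identify corresponding leaves. The resulting graph $Y$ is $3$-regular, bipartite and one-ended.

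Root $Y$ at a leaf with probability $\frac14$, and at level $n\geq1$ with probability $\frac34\cdot2^{-n}$. This rooted graph is unimodular, being the local limit of the same construction on finite binary trees. Its Bernoulli graphing is hyperfinite, since deleting the vertices of level $n$ and above leaves only finite components. We show that $Y$ has no factor-of-iid proper edge $3$-colouring.

Given a proper colouring, each edge $e$ of the canopy tree defines a map $\pi_e$ from the three sheets to the three colours. If $e$ ends at a leaf, then $\pi_e$ is a bijection. Now let $e_1,e_2$ be the edges from a vertex to its children, let $e_3$ be the edge to its parent, and suppose that $\pi_{e_1}$ and $\pi_{e_2}$ are bijections. They disagree on every sheet, so $\pi_{e_2}=\tau\pi_{e_1}$ for a $3$-cycle $\tau$. This forces $\pi_{e_3}=\tau^2\pi_{e_1}$.

By induction, all the maps $\pi_e$ are bijections, and any two differ by an even permutation. So the colouring selects one of the two cyclic orders of the sheets, and this order can be read off at any leaf.

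We finish with a correlation decay argument, as in \cite{bht}. Exchanging two sheets is an automorphism of $Y$, so for a factor of iid each cyclic order has probability $\frac12$. The automorphisms that preserve each sheet act transitively on the leaves. Approximating the factor by one of bounded radius therefore shows that the orders read at two distant leaves are nearly independent. But they are always equal, a contradiction.
\end{proof}

\section{Open questions and remarks}\label{sec:questions}

The complete classification requested in \cite[Question 6.5]{bht} remains open. The natural candidate for its main part is the following.

\begin{question}
Does every connected unimodular transitive $2d$-regular graph that is not two-ended have a factor-of-iid Schreier decoration?
\end{question}

The main obstacle to extending our method is Lemma~\ref{lem:hops}(iii). In the presence of cycles, a route can meet the same chain at two distant places, and its past and future need not be independent.

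\begin{question}
Does every regular bipartite graphing with a spectral gap have a measurable proper edge colouring in which the number of colours equals the degree?
\end{question}

In the proof of Theorem~\ref{thm:stability}, the labels at almost every vertex change only finitely often. We have no local way of recognising the last change.

\begin{question}
Can the decorations of $T_{2d}$ and the edge colourings of $T_D$ be obtained as finitary factors of iid?
\end{question}

\end{document}
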